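\documentclass[11pt]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[a4paper,margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CA}{\mathcal A}
\newcommand{\CB}{\mathcal B}
\newcommand{\CP}{\mathcal P}
\newcommand{\CZ}{\mathcal Z}
\newcommand{\bn}{\mathbf n}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fl}{\mathfrak l}
\newcommand{\ve}{\varepsilon}
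\newcommand{\limav}{\operatorname{lim\,Av}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\nnorm}[1]{|\!|\!| #1 |\!|\!|}

\begin{document}

\title[The optimal degree of nilpotency]{Weighted multiple ergodic averages and the optimal degree of nilpotency}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We sharpen the criterion of Frantzikinakis and Host for weighted multiple ergodic averages with polynomial iterates. For commuting transformations, we prove that mean convergence holds as soon as the Ces\`aro averages of the weight against nilsequences converge, which answers one of their questions. For a single transformation, we determine for every polynomial family the exact degree of nilpotency that the criterion requires. It is given by explicit polynomial identities, and its maximum over $s$ polynomials of degree at most $t$ is $st$. For commuting transformations this bound fails. The method also computes the Host--Kra complexity of every polynomial family. This settles two conjectures that go back to Bergelson, Leibman, and Lesigne: the complexity of $s\geq2$ polynomials is at most $s-1$, and it can differ from their Weyl complexity.
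\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Multiple ergodic averages have been studied intensively ever since H.~Furstenberg used them to prove Szemer\'edi's theorem. For polynomial iterates of commuting transformations, the question of mean convergence was settled by M.~Walsh.

\begin{theorem}[\cite{W12}, see also \cite{Z16}]\label{T:Walsh}
Let $(T_{\vec v})_{\vec v\in\Z^\ell}$ be a measure preserving action on a probability space $(X,\mu)$. Let $\vec p_1,\dots,\vec p_s\colon\Z^d\to\Z^\ell$ be polynomial mappings and $f_1,\dots,f_s\in L^\infty(\mu)$. Then the averages of $T_{\vec p_1(\bn)}f_1\cdots T_{\vec p_s(\bn)}f_s$ along any F\o lner sequence $(I_j)_{j\in\N}$ converge in $L^2(\mu)$.
\end{theorem}

This article is about the weighted averages
\begin{equation}\label{E:weighted}
\frac1{|I_j|}\sum_{\bn\in I_j}w(\bn)\,T_{\vec p_1(\bn)}f_1\cdots T_{\vec p_s(\bn)}f_s .
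\end{equation}
For $d=\ell=1$, B.~Host and B.~Kra \cite{HK09} (linear iterates) and Q.~Chu \cite{C09} (polynomial iterates) showed that their convergence is governed by the scalar averages
\begin{equation}\label{E:scalar}
\frac1{|I_j|}\sum_{\bn\in I_j}w(\bn)\,\psi(\bn),
\end{equation}
where $\psi$ is a nilsequence. Building on \cite{F15}, N.~Frantzikinakis and B.~Host \cite{FH18} treated all $d$ and $\ell$. For polynomials of degree at most $t$, they found $k=k(d,\ell,s,t)$ with the following property. If $w$ is bounded and \eqref{E:scalar} converges for all $k$-step nilsequences and \emph{all} F\o lner sequences, then \eqref{E:weighted} converges in the mean. Two points were left open in \cite[Section~2.7]{FH18}.
\begin{enumerate}[(i)]
\item Most weights of interest have only Ces\`aro averages. In this case convergence of \eqref{E:scalar} gave weak convergence of \eqref{E:weighted}, while mean convergence needed a stronger hypothesis in $2d$ variables. Can this hypothesis be removed?
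\item For nonlinear iterates, $k$ comes from PET induction and is very large. What is the optimal degree of nilpotency? It was expected that it can be inferred from the case of a single transformation.
\end{enumerate}

Much has since been learned about the correlation sequences behind these results. A.~Leibman \cite{L15} had decomposed them into a nil part and a null part when $\ell=1$. This was extended to commuting transformations by J.~Leng \cite{Le25} for linear iterates, and by J.~Andreevski and F.~Hern\'andez \cite{AH26} for polynomial iterates in one variable. Z.~Liu \cite{Li26b} extended the criterion that uses all F\o lner sequences to generalized polynomials and virtually nilpotent groups. These works do not determine the optimal degree for nonlinear iterates.

We answer the first question positively, for all commuting transformations (Theorem~\ref{T:criterion}). We answer the second one completely for a single transformation: the optimal degree for a given family is an explicit algebraic invariant, whose maximum is $st$ (Theorem~\ref{T:single}). For commuting transformations this invariant remains a lower bound, and it can exceed $st$, contrary to the expectation above (Theorem~\ref{T:commuting}). When $\ell\geq2$ we prove the matching upper bound only for nilsystems. As an application, we find the minimal characteristic Host--Kra factor of an arbitrary polynomial family (Theorems~\ref{T:HK} and~\ref{T:Weyl}).

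The results on the degree rest on two facts.
\begin{enumerate}[(i)]
\item The distribution of a polynomial orbit $g(z)\Gamma$ on a nilmanifold is controlled by the Lie algebra generated by the elements $\log\big(g(z)\,\sigma(g(z))^{-1}\big)$, where $\sigma$ runs over the field automorphisms of $\C$. This turns our questions into questions about polynomial identities.
\item In an identity $\sum_{i=0}^sP_i(x+p_i(n))=0$ with essentially distinct polynomials $p_i$, every $P_i$ has degree at most $s-1$.
\end{enumerate}

\section{Precise statement of main results}

\subsection{Notation and definitions}
Numbered references to \cite{FH18} and \cite{L15} follow the arXiv versions. We write $[N]=\{1,\dots,N\}$ and $\E_{\bn\in I}$ for the average over a finite set $I$. We use $\limav$ for a limit of averages that exists along every F\o lner sequence.

\subsubsection{Systems and nilsequences}
A \emph{system} is a Lebesgue probability space with a measure preserving action of $\Z^\ell$. It is a \emph{$k$-step nilsystem} if the space is $G/\Gamma$ with its Haar measure, where $G$ is a $k$-step nilpotent Lie group and $\Gamma$ is a discrete cocompact subgroup, and the action is by commuting elements of $G$. A \emph{$k$-step nilsequence} on $\Z^d$ is obtained by evaluating a continuous function along an orbit of a $k$-step $\Z^d$-nilsystem. The $0$-step nilsequences are the constants.

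For a bounded sequence $a$, let $\norm a_2^2$ be the supremum of $\limsup_j\E_{\bn\in I_j}|a(\bn)|^2$ over all F\o lner sequences. We call $a$ \emph{null} if $\norm a_2=0$. We call it an \emph{approximate $k$-step nilsequence} if it is a $\norm\cdot_2$-limit of $k$-step nilsequences.

\subsubsection{Polynomial families}
A \emph{family} is a tuple $\CP=(\vec p_0,\dots,\vec p_s)$, $s\geq1$, of distinct polynomial mappings $\Z^d\to\Z^\ell$ that vanish at the origin, with $\vec p_0=0$. We let $t$ denote an upper bound for their degrees. The normalization costs nothing, as we can shift and regroup the functions in \eqref{E:weighted}. The \emph{correlation sequences} of $\CP$ are the sequences
\begin{equation}\label{E:correlation}
a(\bn)=\int f_0\cdot T_{\vec p_1(\bn)}f_1\cdots T_{\vec p_s(\bn)}f_s\,d\mu,\qquad f_0,\dots,f_s\in L^\infty(\mu).
\end{equation}

\subsubsection{Polynomial identities}
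\begin{definition}
Let $\phi_0\colon\Z^m\to\Z^{\ell'}$ and $\phi_1,\dots,\phi_u\colon\Z^m\to\Z^\ell$ be polynomial mappings that vanish at the origin. An \emph{identity of rank $r$} is a relation
\begin{equation}\label{E:identity}
Q\big(\phi_0(z_1),\dots,\phi_0(z_r)\big)=\sum_{i=1}^uP_i\big(\phi_i(z_1),\dots,\phi_i(z_r)\big),\qquad z_1,\dots,z_r\in\Z^m,
\end{equation}
where $Q,P_1,\dots,P_u$ are complex polynomials. We let $\kappa(\phi_0;\phi_1,\dots,\phi_u)$ be the supremum of the total degree of $Q$ over all identities of all ranks.

For a family $\CP$ we take $z=(x,\bn)\in\Z^\ell\times\Z^d$ and set
$$
\kappa(\CP):=\kappa\big(\bn;\ (x+\vec p_j(\bn))_{0\leq j\leq s}\big),\qquad
\kappa_i(\CP):=\kappa\big(x+\vec p_i(\bn);\ (x+\vec p_j(\bn))_{j\neq i}\big).
$$
\end{definition}
Note that $\kappa(\CP)\geq1$, because $\vec p_1(\bn)=(x+\vec p_1(\bn))-x$. For $\ell=1$ it suffices to consider $r\leq s$ and $\deg P_i\leq s$ (see Proposition~\ref{P:bounds}). So in this case both invariants are computed by finite dimensional linear algebra.

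\subsection{Convergence results}
\begin{definition}
An integer $k\geq0$ is \emph{admissible} for $\CP$ if the following holds for every F\o lner sequence $(I_j)$ in $\N^d$ and every $w\colon\N^d\to\C$ with $\sup_j\E_{\bn\in I_j}|w(\bn)|^2<\infty$. If the averages \eqref{E:scalar} converge for every $k$-step nilsequence $\psi$, then the averages \eqref{E:weighted} converge in $L^2(\mu)$ for every system and all $f_1,\dots,f_s\in L^\infty(\mu)$. The least admissible integer is denoted by $k(\CP)$.
\end{definition}

\begin{theorem}\label{T:criterion}
For all $d,\ell,s,t\in\N$ there is an integer that is admissible for every family with these parameters. If $t=1$, then $s$ is admissible.
\end{theorem}
\begin{remarks}
$\bullet$ For $I_j=[j]^d$ this solves \cite[Problem~2]{FH18}. For linear iterates, \cite[Theorem~2.4]{FH18} required $(2s-1)$-step nilsequences in $2d$ variables.

$\bullet$ Combining this with the necessity statement that follows \cite[Theorem~2.4]{FH18}, we get a characterization. A bounded sequence is a good universal weight for mean convergence of Ces\`aro averages if and only if its Ces\`aro averages against all nilsequences converge.

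$\bullet$ Here and below, the proofs show that the limit of \eqref{E:weighted} is zero when the limits of \eqref{E:scalar} are all zero.
\end{remarks}

For a single transformation we find the best possible degree.

\begin{theorem}\label{T:single}
If $\ell=1$, then for every family we have
$$
k(\CP)=\kappa(\CP)\leq st .
$$
Equality holds for $p_i(\bn)=in_1^t$, $i=0,\dots,s$.
\end{theorem}

Thus $st$ is the optimal value of $k(d,\ell,s,t)$ when $\ell=1$ or $t=1$. This formula does not persist in general.

\begin{theorem}\label{T:commuting}
Let $\ell\in\N$ be arbitrary.
\begin{enumerate}[(i)]
\item For every family, $k(\CP)\geq\kappa(\CP)$. The failure of $\kappa(\CP)-1$ is witnessed by a bounded weight, Ces\`aro averages, and an ergodic nilsystem.
\item If only ergodic nilsystems (of any step) are allowed, then $\kappa(\CP)$ is admissible. Moreover, $\kappa(\CP)\leq t+t^2+\dots+t^s$.
\item Suppose that $\ell\geq st$ and that every prime factor of $s+1$ exceeds $t$. Then some family has $\kappa(\CP)\geq st+t-1$.
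\end{enumerate}
\end{theorem}
For instance, the iterates $T_1^nT_2^{n^2}$ and $T_3^nT_4^{n^2}$ require $5$-step nilsequences. If the $T_i$ are powers of one transformation, then $4$ steps always suffice.

\subsection{Multiple correlations}
The last two theorems are deduced from the following decomposition.

\begin{theorem}\label{T:correlation}
Let $\CP$ be a family and $k=\kappa(\CP)$.
\begin{enumerate}[(i)]
\item Suppose that $\ell=1$, or that the system is an ergodic nilsystem. Then \eqref{E:correlation} is the sum of a null sequence and a uniform limit of $k$-step nilsequences.
\item There are a correlation sequence $a$ of $\CP$ on an ergodic nilsystem and a bounded sequence $w$ such that $\limav w\,a\neq0$, while $\limav w\,\psi=0$ for every $(k-1)$-step nilsequence $\psi$. In particular, $a$ is not an approximate $(k-1)$-step nilsequence.
\end{enumerate}
\end{theorem}
\begin{remarks}
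$\bullet$ Part~(i) gives the optimal step in the decomposition of \cite{L15}. For arithmetic progressions in ergodic systems it is due to Bergelson, Host, and Kra \cite{BHK05}.

$\bullet$ Take $\vec p_1=(m,n)$, $\vec p_2=(n,m)$, and $P(x)=(x_1-x_2)^2$. Then
$$P(x+\vec p_1)+P(x+\vec p_2)-2P(x)=2(m-n)^2,$$
so $\kappa(\CP)\geq2$. Hence the assertion proposed in \cite[Problem~3]{FH18} is false.
\end{remarks}

\subsection{Applications to characteristic factors}
Let $\ell=1$ and let $\CZ_k$ denote the Host--Kra factors \cite{HK05}. We say that $\CZ_k$ is \emph{characteristic at $i$} if, in every ergodic system, $\limav T^{p_1(\bn)}f_1\cdots T^{p_s(\bn)}f_s=0$ whenever $\E(f_i|\CZ_k)=0$.

\begin{theorem}\label{T:HK}
Let $\ell=1$, $1\leq i\leq s$, and $k\geq1$. Then $\CZ_k$ is characteristic at $i$ if and only if $k\geq\kappa_i(\CP)$. The same holds if only totally ergodic systems are considered. Moreover, $\kappa_i(\CP)\leq s-1$, so $\CZ_{s-1}$ is characteristic for every family with $s\geq2$.
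\end{theorem}

The last assertion was conjectured by Bergelson, Leibman, and Lesigne \cite{BLL07} (see also \cite{F16,K23}). It was known for $s\leq3$ \cite{F08}.

A second conjecture from \cite{BLL07}, restated in \cite{K23} and \cite[Problem~33]{K26}, concerns the order of the minimal characteristic factor, called the Host--Kra complexity. It predicts that this order is already attained on unipotent affine systems, where it is called the Weyl complexity. B.~Kuca \cite{K23} proved this for a large class of families. He also showed that the Weyl complexity is the largest degree that occurs in an identity $\sum_iP_i(x+p_i(n))=0$. So the conjecture says that identities of rank one suffice.

\begin{theorem}\label{T:Weyl}
The polynomials
$$n,\quad 2n,\quad 3n,\quad 4n,\quad n^3,\quad n^3-n^2+n,\quad n^3-2n^2+n$$
have Weyl complexity $3$ and Host--Kra complexity at least $4$.
\end{theorem}

\subsection{Open problems}
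For general systems with $\ell,t\geq2$, the upper bound for $k(\CP)$ in Theorem~\ref{T:criterion} still comes from PET induction. What we lack is a reduction to nilsystems.

\medskip\noindent{\bf Problem 1.} {\em Is $k(\CP)=\kappa(\CP)$ for every family when $\ell\geq2$?}

\medskip\noindent{\bf Problem 2.} {\em Find the maximum of $\kappa(\CP)$ for given $s,t\geq2$ and unrestricted $\ell$.}

\section{Degrees of polynomial identities}

\subsection{Identities of rank one}
We start with a bound for the order of vanishing of a sum of exponentials. The extra parameter $\rho$ is what makes the induction work.

\begin{lemma}\label{L:order}
Let $t\geq0$, and let $p_0,\dots,p_s\in\C[n]$ be distinct, of degree at most $t$, with zero constant terms. Let $c_0,\dots,c_s\in\C[\lambda]$ be not all zero, and let $o$ be the least of their orders at $\lambda=0$. Then the power series
$$
E(\lambda,n):=\sum_{i=0}^sc_i(\lambda)\,e^{\lambda p_i(n)}
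$$
is nonzero. Furthermore, if $\rho\geq0$ and $\rho t<1$, then every monomial $\lambda^an^b$ of $E$ that minimizes $a-\rho b$ satisfies $a\leq o+s$.
\end{lemma}
\begin{proof}
Every monomial of $E$ satisfies $b\leq t(a-o)$. So if $E\neq0$, the minimizers form a nonempty finite set.

We use induction on $t$. If $t=0$, then $s=0$ and $E=c_0$, and the claim is clear. Let $t\geq1$. We discard the indices with $c_i=0$ and group the others by the coefficient of $n^t$ in $p_i$. This gives
$$
E=\sum_je^{\beta_j\lambda n^t}E_j .
$$
Here the $\beta_j$ are distinct, and $E_j$ is a sum of the same kind with $s_j+1$ terms and polynomials of degree at most $t-1$. We have $\sum_j(s_j+1)=s+1$. Let $o_j$ be the least order of the coefficients of $E_j$, and number the groups so that $o_1=o$.

Give the monomial $\lambda^an^b$ the weight $a-b/t$. The induction hypothesis applies to $E_j$ with $\rho=1/t$. Hence $E_j\neq0$, and its monomials of least weight $\nu_j$ satisfy
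\begin{equation}\label{E:cluster}
a\leq o_j+s_j,\qquad b\leq(t-1)(a-o_j)\leq ts_j .
\end{equation}
Let $\nu:=\min_j\nu_j\geq0$ and $J:=\{j\colon\nu_j=\nu\}$. The monomial $v:=\lambda n^t$ has weight $0$. The monomials of weight $\nu$ are $\lambda^{a^*}n^{b^*}v^m$ for $m\geq0$, where $a^*=\lceil\nu\rceil$ and $0\leq b^*<t$. Therefore $E$ has no monomial of weight less than $\nu$, and its part of weight $\nu$ is
$$
\lambda^{a^*}n^{b^*}\sum_{j\in J}R_j(v)\,e^{\beta_jv}.
$$
The $R_j$ are nonzero polynomials, and by \eqref{E:cluster} they satisfy $\deg R_j\leq s_j$ and $a^*+\deg R_j\leq o_j+s_j$.

The last sum is a nonzero solution of a linear differential equation with constant coefficients and order $\sum_{j\in J}(\deg R_j+1)$. So it vanishes at $v=0$ to a smaller order. It follows that $E$ has a monomial $\lambda^an^b$ of weight $\nu$ with
$$
a\leq a^*-1+\sum_{j\in J}(\deg R_j+1).
$$
If $1\in J$ we use $a^*+\deg R_1\leq o+s_1$, and otherwise we use $a^*\leq\lceil\nu_1\rceil\leq o+s_1$. In both cases
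$$a\leq o+s_1+\sum_{j\neq1}(s_j+1)=o+s.$$

Finally, let $\lambda^{a'}n^{b'}$ be a minimizer for $\rho$. Then $a'-\rho b'\leq a-\rho b$ and $a'-b'/t\geq a-b/t$. Subtracting $\rho t$ times the second inequality from the first gives $(1-\rho t)a'\leq(1-\rho t)a$. Hence $a'\leq o+s$.
\end{proof}

\begin{corollary}\label{C:rankone}
Let $s\geq1$, and let $p_0,\dots,p_s\in\C[\bn]$ be distinct with zero constant terms. If $P_0,\dots,P_s\in\C[y]$ satisfy $\sum_iP_i(x+p_i(\bn))=0$, then $\deg P_i\leq s-1$ for every $i$.
\end{corollary}
\begin{proof}
Restricting $\bn$ to a generic line through the origin, we can assume that $d=1$. Suppose that the $P_i$ are not all zero and let $D$ be their largest degree. Put $c_i(\lambda):=\sum_{j=0}^DP_i^{(D-j)}(0)\lambda^j$. Then $o=0$, and $P_i(y)$ is the coefficient of $\lambda^D$ in $c_i(\lambda)e^{\lambda y}$.

The identity says that the coefficient of $\lambda^D$ in $e^{\lambda x}E(\lambda,n)$ vanishes for all $x$. This forces $\lambda^{D+1}$ to divide $E$. Lemma~\ref{L:order} with $\rho=0$ now gives $D+1\leq s$.
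\end{proof}

\subsection{Identities of higher rank}
The next lemma is a linear counterpart of the commutator argument used for orbit closures, for example in \cite{Li26a}.

\begin{lemma}\label{L:cover}
Let $\beta\colon\Z_+\to\Z_+$ satisfy $\beta(a)+\beta(b)\leq\beta(a+b)$ for all $a,b$. Suppose that for every nonempty $I\subset[u]$, every identity \eqref{E:identity} of rank one with $P_i=0$ for $i\notin I$ has $\deg Q\leq\beta(|I|-1)$. Then $\kappa(\phi_0;\phi_1,\dots,\phi_u)\leq\beta(u-1)$.
\end{lemma}
\begin{proof}
Note that $\beta(0)=0$ and that $\beta$ is nondecreasing. Take an identity of rank $r$ and a monomial $y_1^{\alpha_1}\cdots y_r^{\alpha_r}$ with $\sum_j|\alpha_j|>\beta(u-1)$. We show that its coefficient in $Q$ is zero.

Let $m_j$ be the least $m<u$ with $\beta(m)\geq|\alpha_j|$, and let $m_j:=u$ if there is none. If $\sum_jm_j\leq u-1$, then $\sum_j|\alpha_j|\leq\sum_j\beta(m_j)\leq\beta(u-1)$, which is false. So we can cover $[u]$ by sets $I_1,\dots,I_r$ with $|I_j|=m_j$.

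For each $j$ there is a linear form $\xi_j$ on $\C[z]$ that annihilates all $P\circ\phi_i$ with $i\in I_j$, and that sends every $R\circ\phi_0$ to the coefficient of $y^{\alpha_j}$ in $R$. Indeed, if $m_j=0$, then $\alpha_j=0$ and we evaluate at the origin. If $m_j\geq1$, the two requirements are compatible, because $R\circ\phi_0=\sum_{i\in I_j}P_i\circ\phi_i$ implies $\deg R\leq\beta(m_j-1)<|\alpha_j|$.

Now apply $\xi_1\otimes\dots\otimes\xi_r$ to \eqref{E:identity}. The right side gives $0$, and the left side gives the coefficient in question.
\end{proof}

\begin{proposition}\label{P:bounds}
\begin{enumerate}[(i)]
\item If $\ell=1$, then $\kappa_i(\CP)\leq s-1$ for $0\leq i\leq s$, and $\kappa(\CP)\leq st$. The last bound is attained for $p_i(\bn)=in_1^t$.
\item For every $\ell$ we have $\kappa(\CP)\leq t+\dots+t^s$.
\item Under the assumptions of Theorem~\ref{T:commuting}(iii), some family has $\kappa(\CP)\geq st+t-1$.
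\end{enumerate}
\end{proposition}
\begin{proof}
We prove (i). The bound for $\kappa_i$ follows from Corollary~\ref{C:rankone} and Lemma~\ref{L:cover}, with $u=s$ and $\beta(m)=m$. Next, consider an identity
$$
Q(\bn_1,\dots,\bn_r)=\sum_{i=0}^sP_i\big(x_1+p_i(\bn_1),\dots,x_r+p_i(\bn_r)\big).
$$
Differentiating in $x_j$ removes $Q$, so $\deg\partial_jP_i\leq\kappa_i(\CP)\leq s-1$ for all $i,j$. Hence $\deg P_i\leq s$ and $\deg Q\leq st$. Moreover, each monomial involves at most $s$ of the $r$ blocks of variables. Setting the other blocks to zero shows that ranks $r\leq s$ suffice. The bound is attained because
$$\sum_{i=0}^s(-1)^{s-i}\binom si(x+in_1^t)^s=s!\,n_1^{st}.$$

We prove (ii). By Lemma~\ref{L:cover} with $\beta(m)=t+\dots+t^m$, it suffices to show that $Q(\bn)=\sum_{i=0}^mP_i(x+\vec p_i(\bn))$ implies $\deg Q\leq\beta(m)$, for any mappings $\vec p_i$ of degree at most $t$. Restricting to a generic line, we can assume that $d=1$.

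Let $D_i:=\partial_n-\vec p_i{}'(n)\cdot\nabla_x$, and let $M_j(b)$ be the span of the polynomials $n^cP(x+\vec p_j(n))$ with $c\leq b$. Every $D_i$ maps $M_j(b)$ into $M_j(b+t-1)$, and $D_j^{b+1}$ annihilates $M_j(b)$. Since $(t-1)(1+t+\dots+t^{j-1})=t^j-1$, the operator $D_m^{t^m}\cdots D_1^tD_0$ annihilates every $P_j(x+\vec p_j(n))$. It acts on $Q$ as $\partial_n^{1+\beta(m)}$, so $\deg Q\leq\beta(m)$.

We prove (iii). We can take $d=1$ and $\Z^\ell=(\Z^t)^s$. For $1\leq i\leq s$, let $\vec p_i(n)$ be $(n,\dots,n^t)$ in the $i$-th block and $0$ elsewhere. For $\lambda\in\C^t$, write $p(n)=\sum_{m=1}^t\lambda_mn^m$ and $e^{p(n)}=\sum_bh_b(\lambda)n^b$. With $\omega$ a primitive $(s+1)$-th root of unity, we have
$$
E(n):=\sum_{i=0}^s\omega^ie^{p(\omega^in)}=(s+1)\sum_{b\equiv s\ (\mathrm{mod}\ s+1)}h_b(\lambda)\,n^b .
$$
The first $t-1$ polynomials $h_b$ in this sum vanish at the origin of $\C^t$, so they have a common zero $\lambda\neq0$. Fix such a $\lambda$. Every $m\leq t$ is coprime to $s+1$, so the polynomials $p(\omega^in)$ are distinct and $E\neq0$. Thus $e^{-p(n)}E(n)=cn^D+\cdots$, where $c\neq0$ and
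$$D\geq s+(t-1)(s+1)=st+t-1.$$

Consider the linear forms $\xi_\ve(x):=\sum_{i,m}(\omega^{im}-1)\lambda_m\ve^mx_{i,m}$. They satisfy $\xi_\ve(\vec p_i(n))=p(\omega^i\ve n)-p(\ve n)$ for $0\leq i\leq s$. Hence
$$
\sum_{i=0}^s\omega^ie^{\xi_\ve(x+\vec p_i(n))}=e^{\xi_\ve(x)}\big(c\,\ve^Dn^D+O(\ve^{D+1})\big).
$$
Let $P(x)$ be the coefficient of $\ve^D$ in $e^{\xi_\ve(x)}$. Then $\sum_i\omega^iP(x+\vec p_i(n))=cn^D$.
\end{proof}

\section{Polynomial orbits on nilmanifolds}

\subsection{Some classical facts}\label{SS:facts}
From now on $G$ and $L$ denote connected, simply connected nilpotent Lie groups, with lattices $\Gamma,\Lambda$ and Lie algebras $\fg,\fl$. Their lower central series are written $G_j,\fg_j$ and $L_j,\fl_j$.

We use the basic theory of Mal'cev (see \cite[Chapter~5]{CG90}). The $\Q$-span $\fg_\Q$ of $\log\Gamma$ is a rational form of $\fg$, and $\log\Gamma$ contains an additive lattice of $\fg_\Q$. We put $G_\Q:=\exp\fg_\Q$. A connected subgroup $H$ is \emph{rational} if its Lie algebra is spanned by elements of $\fg_\Q$. In this case $H\gamma\Gamma/\Gamma$ is a compact nilmanifold for every $\gamma\in G_\Q$. The groups $G_j$ are rational.

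A map $g\colon\Z^m\to G$ is \emph{polynomial} if $\log g$ is. A homomorphism $\Z^m\to L$ is \emph{generic} if its image lies in no proper rational subgroup. We need the following results.
\begin{enumerate}[(a)]
\item Let $g$ be polynomial. Suppose that for every nonzero continuous homomorphism $\eta\colon G\to\R$ with $\eta(\Gamma)\subset\Z$, the polynomial $\eta\circ g$ has an irrational nonconstant coefficient. Then $g(z)\Gamma$ is equidistributed in $G/\Gamma$ along every F\o lner sequence. This is the theorem of Leibman \cite{L05b} combined with that of Weyl. Also, orbit closures in nilsystems are uniquely ergodic nilsystems \cite{L05b}.
\item Every $k$-step nilsystem embeds in some $G/\Gamma$, with $G$ of step at most $k$, so that its transformations become translations \cite[1.11]{L05a}. Hence a $k$-step nilsequence has the form $\Psi(\tau_1^{n_1}\cdots\tau_d^{n_d}\Gamma)$. We do not assume that the $\tau_a$ commute in $G$.
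\item Every polynomial orbit $g(z)\Gamma$ is a continuous image of an orbit $h(z)\Lambda$, where $h\colon\Z^m\to L$ is a homomorphism. One takes for $L$ the semidirect product of a group of polynomial maps with the group $\R^m$ of shifts (see \cite{L05b} and \cite[Appendix~C]{GTZ12}).
\end{enumerate}
By (b) and (c), after shrinking $L$, every nilsequence has the form $\Phi(h(\bn)\Lambda)$ with $h$ generic and $\Phi$ continuous.

\subsection{Conjugation by automorphisms of $\C$}
A field automorphism $\sigma$ of $\C$ acts on $\fg_\C=\fg_\Q\otimes\C$ through the second factor. It preserves brackets, so it induces an automorphism of the group $\exp\fg_\C$ that fixes $G_\Q$. For a polynomial map $g$ with $g(0)=1$, put
$$
W^g_\sigma(z):=\log\big(g(z)\,\sigma(g(z))^{-1}\big).
$$
This is a polynomial in $z$ with coefficients in $\fg_\C$ and no constant term. Let $\fh(g)$ be the complex Lie algebra generated by all the values $W^g_\sigma(z)$. It contains all the coefficients of the polynomials $W^g_\sigma$.

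\begin{lemma}\label{L:galois}
Let $g\colon\Z^m\to G$ be polynomial with $g(0)=1$. Then $g(z)\Gamma$ has a limit distribution $\nu$, which is the same for all F\o lner sequences, and whose support contains the orbit. Moreover, $\nu$ is invariant under $\exp Z$ for every $Z\in\fg\cap\fh(g)$.
\end{lemma}
\begin{proof}
We first factor $g$, as Green and Tao do in \cite[Corollary~1.12]{GT12}. Consider all factorizations $g=g'\gamma$ into polynomial maps equal to $1$ at the origin, where $\gamma$ takes values in $G_\Q$ and $g'$ takes values in a rational subgroup $H$. Choose one with $\dim H$ minimal.

Let $\eta\colon H\to\R$ be a nonzero continuous homomorphism that is rational on $H\cap G_\Q$. We claim that $\eta\circ g'$ has an irrational coefficient. Suppose not, and pick $Z\in\fg_\Q$ with $\exp Z\in H$ and $\eta(\exp Z)=1$. The map $\gamma_1(z):=\exp(\eta(g'(z))Z)$ takes values in $G_\Q$, and $g'\gamma_1^{-1}$ takes values in $\ker\eta$. The factorization $g=(g'\gamma_1^{-1})(\gamma_1\gamma)$ then contradicts minimality.

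The polynomial $\log(\gamma(z)^{-1}\gamma(z+z'))$ has rational coefficients and vanishes for $z'=0$. So for some $q\in\N$, the point $\gamma(z)\Gamma$ is constant on each coset $z_0+q\Z^m$. The restriction of $\eta\circ g'$ to such a coset still has an irrational nonconstant coefficient. By (a), the points $g(z)\Gamma$ with $z\in z_0+q\Z^m$ lie in $H\gamma(z_0)\Gamma/\Gamma$ and are equidistributed there.

Thus $\nu$ is the average of the Haar measures of these nilmanifolds, and it is $H$-invariant. Finally, $\sigma$ fixes $\gamma(z)$ and preserves the complexification of $H$. Hence $W_\sigma^g=W_\sigma^{g'}$ takes values in the complexified Lie algebra of $H$, which therefore contains $\fh(g)$.
\end{proof}

\subsection{From degree bounds to invariance}
Let $\phi_0,\dots,\phi_u$ be as in \eqref{E:identity}.

\begin{proposition}\label{P:invariance}
Let $k\geq1$ and $k\geq\kappa(\phi_0;\phi_1,\dots,\phi_u)$. Let $h\colon\Z^{\ell'}\to L$ be a generic homomorphism, and let $g\colon\Z^\ell\to G$ be polynomial with $g(0)=1$. Then the limit distribution of
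$$
\big(h(\phi_0(z))\Lambda,\ g(\phi_1(z))\Gamma,\ \dots,\ g(\phi_u(z))\Gamma\big)
$$
is invariant under $L_{k+1}$ acting on the first coordinate.
\end{proposition}
\begin{proof}
Write $U_\sigma:=W^g_\sigma$ and $V_\sigma(y):=W^h_\sigma(y)=\sum_{\alpha\neq0}V_{\sigma,\alpha}y^\alpha$. The Lie algebra $\fh$ attached to the sequence in the statement is generated by the vectors
\begin{equation}\label{E:generators}
\big(V_\sigma(\phi_0(z)),\ U_\sigma(\phi_1(z)),\ \dots,\ U_\sigma(\phi_u(z))\big).
\end{equation}
For $D\geq1$, let $\ff_D\subset\fl_\C$ be the span of all iterated brackets $B(V_{\sigma_1,\alpha_1},\dots,V_{\sigma_r,\alpha_r})$ with $r\geq1$ and $\sum_j|\alpha_j|\geq D$. Then $[\ff_D,\ff_{D'}]\subset\ff_{D+D'}$. By Lemma~\ref{L:galois}, it suffices to prove the inclusions
$$\ff_{k+1}\times\{0\}^u\subset\fh\qquad\text{and}\qquad\fl_{k+1}\subset\ff_{k+1}.$$

For the first one, let $\xi=(\xi_0,\dots,\xi_u)$ be a linear form that vanishes on $\fh$. Form the bracket $B$ of the vectors \eqref{E:generators} taken at $(\sigma_1,z_1),\dots,(\sigma_r,z_r)$, and apply $\xi$. The result is an identity \eqref{E:identity} of rank $r$, with
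$$
Q(y_1,\dots,y_r)=\xi_0\big(B(V_{\sigma_1}(y_1),\dots,V_{\sigma_r}(y_r))\big).
$$
Hence $\deg Q\leq k$. The coefficient of $y_1^{\alpha_1}\cdots y_r^{\alpha_r}$ in $Q$ is $\xi_0(B(V_{\sigma_1,\alpha_1},\dots,V_{\sigma_r,\alpha_r}))$. So $\xi_0$ vanishes on $\ff_{k+1}$, and the first inclusion follows.

For the second one, write $h(y)=\exp(\sum_ay_aX_a)$, where the $X_a\in\fl$ commute. Since $h$ is a homomorphism, we have
$$
\mathrm{Ad}(h(y'))\,V_\sigma(y)=\log\big(\exp V_\sigma(y+y')\cdot\exp(-V_\sigma(y'))\big).
$$
By the Baker--Campbell--Hausdorff formula, a monomial of total degree $D$ in $(y,y')$ has its coefficient on the right side in $\ff_D$. Comparing the coefficients of $y'_ay^\alpha$ gives $[X_a,V_{\sigma,\alpha}]\in\ff_{|\alpha|+1}$. The Jacobi identity then gives $[X_a,\ff_D]\subset\ff_{D+1}$ for every $D$.

Consequently $\mathfrak b:=\ff_1+\sum_a\C X_a$ is a Lie algebra. The linear coefficients of $V_\sigma$ are $X_a-\sigma(X_a)$, so $\mathfrak b$ contains every $\sigma(X_a)$. The Lie algebra generated by the elements $\sigma(X_a)$ is stable under all automorphisms of $\C$. It is therefore defined over $\Q$, because these automorphisms fix its reduced echelon basis. As $h$ is generic, this algebra is $\fl_\C$, and so $\mathfrak b=\fl_\C$.

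Since the $X_a$ commute, we get $[\fl,\fl]\subset\ff_2$ and $[\fl,\ff_D]\subset\ff_{D+1}$. By induction, $\fl_D\subset\ff_D$ for every $D\geq2$.
\end{proof}

\subsection{From identities to correlations}
Conversely, every identity produces an obstruction. The groups below are variants of the matrix groups that generate bracket polynomials \cite{BL07}.

\begin{proposition}\label{P:converse}
Suppose that \eqref{E:identity} holds with $\deg Q=k\geq1$. Then there are nilsequences $w$ on $\Z^{\ell'}$ and $b_1,\dots,b_u$ on $\Z^\ell$ such that
\begin{equation}\label{E:nonzero}
\limav w(\phi_0(z))\prod_{i=1}^ub_i(\phi_i(z))\neq0,
\end{equation}
while $\limav w\,\psi=0$ for every $(k-1)$-step nilsequence $\psi$. The sequences $b_i$, and also $w$ if $\ell'=\ell$, come from continuous functions along one orbit of an ergodic nilsystem. If $\ell=1$, this nilsystem can be taken totally ergodic.
\end{proposition}
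\begin{proof}
Fix a monomial $y_1^{\alpha_1}\cdots y_r^{\alpha_r}$ of degree $k$ that occurs in $Q$. Setting $z_j=0$ whenever $\alpha_j=0$, we can assume that all $\alpha_j$ are nonzero. For each $j$ in turn, we subtract from the identity its value at $z_j=0$. After this, every monomial of $Q$ and of the $P_i$ involves all $r$ blocks of variables. Let $D$ bound the degrees of these polynomials.

\emph{The nilmanifolds.} Let $\CA$ be the real associative algebra without unit that is generated by symbols $E_{j,\alpha}$, for $j\in[r]$ and $\alpha\in\Z_+^\ell$ with $1\leq|\alpha|\leq D$, subject to
$$E_{j,\alpha}E_{j',\alpha'}=0\quad\text{unless } j'=j+1.$$
The nonzero words form a basis of $\CA$ and have length at most $r$. The group $G:=1+\CA$ is nilpotent, with Lie algebra $\CA$, and its integer points form a lattice $\Gamma$. Choose algebraically independent reals $\beta_1,\dots,\beta_r$ and $q\in\N$, and set
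$$
v_j(y):=\sum_\alpha(qy)^\alpha E_{j,\alpha},\qquad g(y):=1+\sum_{j=1}^r\beta_jv_j(y).
$$
Define $\CA',G',\Gamma',v_j',g'$ in the same way with $\ell'$ in place of $\ell$.

By (a) and (c), $g(y)\Gamma$ is a continuous image of an orbit in an ergodic nilsystem. If $\ell=1$, take the nilsystem obtained for $q=1$, and then choose $q$ so that the orbit closure under the $q$-th power of its transformation is connected. This orbit closure is a totally ergodic nilsystem \cite{HK18}. If $\ell>1$, take $q=1$.

\emph{Proof of \eqref{E:nonzero}.} Let $\CB$ be the subalgebra of $\CA'\times\CA^u$ generated by the vectors
$$\mathbf v_j(z):=\big(v'_j(\phi_0(z)),v_j(\phi_1(z)),\dots,v_j(\phi_u(z))\big).$$
It is rational and graded by word length. Its part of length $r$ is spanned by the products $\mathbf v_1(z_1)\cdots\mathbf v_r(z_r)$. The coefficients of $Q(y/q)$ and of the polynomials $-P_i(y/q)$ define a linear form on the words of length $r$. By \eqref{E:identity}, this form annihilates all these products. It does not annihilate $(E,0,\dots,0)$, where $E:=E_{1,\alpha_1}\cdots E_{r,\alpha_r}\in\CA'$. Hence $(E,0,\dots,0)\notin\CB$.

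The orbit $(g'(\phi_0(z))\Gamma',g(\phi_1(z))\Gamma,\dots,g(\phi_u(z))\Gamma)$ lies in the compact submanifold $M$ defined by the rational subgroup $1+\CB$. For small $\ve>0$ put $\theta:=1+\ve E$. Then the central element $(\theta,1,\dots,1)$ moves $M$ to a set disjoint from $M$. So it does not preserve the limit distribution of the orbit. By the Stone--Weierstrass theorem, there are continuous functions $\varphi,F_1,\dots,F_u$ such that \eqref{E:nonzero} holds with
$$
w(y):=\varphi(\theta g'(y)\Gamma')-\varphi(g'(y)\Gamma'),\qquad b_i(y):=F_i(g(y)\Gamma).
$$

\emph{Orthogonality.} By (b), write $\psi(y)=\Psi(h(y)\Lambda)$, where $L$ has step at most $k-1$ and $h(y)=\prod_a\tau_a^{y_a}$. By the Baker--Campbell--Hausdorff formula, the coefficient of $y^\alpha$ in $W^h_\sigma$ lies in $(\fl_{|\alpha|})_\C$.

Let $\sigma_j$ be an automorphism of $\C$ that sends $\beta_j$ to $\beta_j-1$ and fixes the other $\beta_{j'}$. The coefficient of $y^{\alpha_j}$ in $W^{g'}_{\sigma_j}$ is $q^{|\alpha_j|}E_{j,\alpha_j}$ plus longer words. Let $Z_j$ be the coefficient of $y^{\alpha_j}$ in $W^{(g',h)}_{\sigma_j}$. Since $\sum_j|\alpha_j|=k$ and $\fl_k=0$, we get
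$$
[Z_1,[Z_2,\dots[Z_{r-1},Z_r]\dots]]=(q^kE,0).
$$
By Lemma~\ref{L:galois}, the limit distribution of $(g'(y)\Gamma',h(y)\Lambda)$ is invariant under $(\theta,1)$. Therefore $\limav w\,\psi=0$.
\end{proof}

\section{Decomposition of correlation sequences}

\subsection{Preliminaries}
Consider an ergodic nilsystem $X$, a point $x_0\in X$, and continuous functions $f_i$. Put $b_i(x):=f_i(T_xx_0)$ for $x\in\Z^\ell$. By unique ergodicity, the sequence \eqref{E:correlation} is the average over $x$ of $\prod_ib_i(x+\vec p_i(\bn))$. Hence, for every nilsequence $w$,
\begin{equation}\label{E:joint}
\limav_{\bn}\,w(\bn)\,a(\bn)=\limav_{(x,\bn)}\,w(\bn)\prod_{i=0}^sb_i(x+\vec p_i(\bn)).
\end{equation}
Indeed, the right side exists by Lemma~\ref{L:galois}, and we can compute it along sets $[M_j]^\ell\times I_j$ with $M_j$ growing fast enough.

We also use the following known results.
\begin{enumerate}[(A)]
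\item Let $\ell=1$. For every family there is $K\in\N$ such that $\CZ_K$ is characteristic at every $i\in[s]$ \cite{L05c}. In an ergodic system, $\CZ_K$ is an inverse limit of ergodic $K$-step nilsystems \cite{HK05}.

Apply the first statement to the ergodic components of $\mu\times\mu$, and use the inequality $\nnorm{f\otimes\overline f}_{K+1}\leq\nnorm f_{K+2}^2$ for the Host--Kra seminorms. This shows that in an ergodic system the sequence \eqref{E:correlation} is null whenever $\E(f_i|\CZ_{K+1})=0$ for some $i\in[s]$.
\item Let $\ell=1$, or let the system be a nilsystem. Then for every $\ve>0$, the sequence \eqref{E:correlation} is the sum of a nilsequence, a null sequence, and a sequence bounded by $\ve$. This follows from \cite[Theorems~0.1 and~0.3]{L15}, after approximating the $f_i$ by simple or continuous functions.
\item The set of sums of a null sequence and a uniform limit of $k$-step nilsequences is closed in the uniform norm \cite[Lemma~2.3]{L15}.
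\end{enumerate}

\subsection{Proof of Theorem~\ref{T:correlation}}
Part (ii) follows from Proposition~\ref{P:converse} and \eqref{E:joint}.

We prove (i). Let $h\colon\Z^d\to L$ be a generic homomorphism, $\varphi\in C(L/\Lambda)$, and $\theta\in L_{k+1}$. We claim that
\begin{equation}\label{E:orthogonal}
\lim_{N\to\infty}\E_{\bn\in[N]^d}\,a(\bn)\big(\varphi(\theta h(\bn)\Lambda)-\varphi(h(\bn)\Lambda)\big)=0 .
\end{equation}
For continuous functions on an ergodic nilsystem, this follows from \eqref{E:joint} and Proposition~\ref{P:invariance}.

Property \eqref{E:orthogonal} is preserved under uniform limits in $a$ and under the addition of null sequences. Approximating the $f_i$ in $L^2(\mu)$ by uniformly bounded functions approximates $a$ uniformly. So \eqref{E:orthogonal} holds for bounded functions on ergodic nilsystems and on their inverse limits. If $\ell=1$, then by (A) it holds for all ergodic systems. By the ergodic decomposition and dominated convergence, it then holds for all systems. This proves the claim.

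Now let $\ve>0$. By (B), we can write
$$a(\bn)=\Phi(h(\bn)\Lambda)+a'(\bn)+a''(\bn),$$
where $h$ is generic, $\Phi$ is continuous, $a'$ is null, and $\norm{a''}_\infty\leq\ve$. Let $\nu$ be the limit distribution of $h(\bn)\Lambda$. By Proposition~\ref{P:invariance}, it is invariant under $L_{k+1}$. For $\theta\in L_{k+1}$ and continuous $\varphi$, \eqref{E:orthogonal} gives
$$
\Big|\int(\Phi\circ\theta^{-1}-\Phi)\,\varphi\,d\nu\Big|=\Big|\int\Phi\,(\varphi\circ\theta-\varphi)\,d\nu\Big|\leq2\ve\norm\varphi_{L^1(\nu)} .
$$
Thus $|\Phi\circ\theta^{-1}-\Phi|\leq2\ve$ on the support of $\nu$, which contains the orbit.

Let $\Phi'$ be the average of $\Phi$ over the compact orbits of $L_{k+1}$. It is a continuous function on the $k$-step nilmanifold $L/L_{k+1}\Lambda$, and it differs from $\Phi$ by at most $2\ve$ along the orbit. So $a$ is within $3\ve$, uniformly, of the sum of a $k$-step nilsequence and a null sequence. We conclude by (C). \qed

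\section{Convergence criteria for weighted averages}

\subsection{From weak convergence to mean convergence}
The next result uses convergence on the product system. Liu \cite{Li26b} uses the same device for weights that have averages along all F\o lner sequences. Here the weight is only assumed to be bounded in mean square.

\begin{proposition}\label{P:weak}
Let $(I_j)$ be a F\o lner sequence and suppose that $\sup_j\E_{\bn\in I_j}|w(\bn)|^2<\infty$. If the averages \eqref{E:weighted} converge weakly in $L^2(\mu)$, then they converge in norm.
\end{proposition}
\begin{proof}
Let $F_\bn:=\prod_{i=1}^sT_{\vec p_i(\bn)}f_i$. Let $A_j$ be the averages \eqref{E:weighted}, let $A$ be their weak limit, and put $g_j:=A_j-A$.

By Theorem~\ref{T:Walsh} on $X\times X$, the functions $K_j:=\E_{\bn\in I_j}F_\bn\otimes\overline{F_\bn}$ converge in the norm of $L^2(\mu\times\mu)$. Since $g_j\to0$ weakly, also $g_j\otimes\overline{g_j}\to0$ weakly in $L^2(\mu\times\mu)$. Therefore
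$$
\E_{\bn\in I_j}|\langle F_\bn,g_j\rangle|^2=\langle K_j,\,g_j\otimes\overline{g_j}\rangle\to0 .
$$
By the Cauchy--Schwarz inequality in $\bn$, we get $\langle A_j,g_j\rangle\to0$. As $\langle A,g_j\rangle\to0$ too, we conclude that $\norm{g_j}_{L^2(\mu)}\to0$.
\end{proof}

\subsection{Proof of Theorems~\ref{T:criterion}, \ref{T:single}, and \ref{T:commuting}}
Fix a system in which every correlation sequence of $\CP$ is an approximate $k$-step nilsequence. Suppose that \eqref{E:scalar} converges for all $k$-step nilsequences. By the Cauchy--Schwarz inequality, $\E_{\bn\in I_j}w(\bn)a(\bn)$ converges for every correlation sequence $a$. The averages \eqref{E:weighted} are bounded in $L^2(\mu)$, and $f_0\in L^\infty(\mu)$ is arbitrary, so they converge weakly. By Proposition~\ref{P:weak}, they converge in norm.

By \cite[Theorem~2.5]{FH18}, the assumption on the system always holds for some $k=k(d,\ell,s,t)$, and it holds for $k=s$ when $t=1$. This proves Theorem~\ref{T:criterion}. By Theorem~\ref{T:correlation}(i), it holds for $k=\kappa(\CP)$ when $\ell=1$, and also for ergodic nilsystems.

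Next we show that $\kappa(\CP)-1$ is not admissible. Take $a$ and $w$ from Theorem~\ref{T:correlation}(ii), and let $c:=\limav w\,a\neq0$. Put
$$
w':=w\cdot\mathbf 1_S,\qquad S:=\bigcup_{j\geq1}\big([(2j+1)!]^d\setminus[(2j)!]^d\big).
$$
Let $\psi$ be a $(\kappa(\CP)-1)$-step nilsequence. The sum of $w'\psi$ over $[N]^d$ is a signed combination of sums of $w\psi$ over cubes, whose sides are factorials at most $N$ and possibly $N$ itself. So it is $o(N^d)$. On the other hand, $\E_{\bn\in[N]^d}w'(\bn)a(\bn)$ tends to $c$ along $N=(2j+1)!$ and to $0$ along $N=(2j)!$. Hence the averages \eqref{E:weighted} with weight $w'$ do not even converge weakly.

The remaining assertions of Theorems~\ref{T:single} and \ref{T:commuting} are contained in Proposition~\ref{P:bounds}. \qed

\section{Applications to characteristic factors}

\subsection{Proof of Theorem~\ref{T:HK}}
The bound $\kappa_i(\CP)\leq s-1$ is part of Proposition~\ref{P:bounds}.

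Suppose that $k\geq\kappa_i(\CP)$ and $\E(f_i|\CZ_k)=0$. By Theorem~\ref{T:Walsh}, it suffices to show that $\limav a=0$ for every $f_0$. Projecting $f_i$ onto a factor keeps it orthogonal to the factor $\CZ_k$ of that factor. So by (A) and approximation, we can assume that $X$ is an ergodic nilsystem. By (b), we can then identify $X$ with the closure of an orbit $h(x)\Lambda$, where $h\colon\Z\to L$ is a generic homomorphism.

Let $\nu$ be the limit distribution of $\big(h(x+p_j(\bn))\Lambda\big)_{0\leq j\leq s}$. All its marginals equal $\mu$. By \eqref{E:joint} and density, for all bounded $f_0,\dots,f_s$ we have
$$
\limav a=\int f_0\otimes\dots\otimes f_s\,d\nu .
$$
As a function of $f_i$, this is a bounded linear form on $L^2(\mu)$. By Proposition~\ref{P:invariance} it is invariant under $L_{k+1}$, so it is represented by an $L_{k+1}$-invariant function. Such a function factors through the image of $X$ in $L/L_{k+1}\Lambda$. This image is a $k$-step nilsystem, so the function is $\CZ_k$-measurable. Hence $\limav a=0$.

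Conversely, suppose that $k<\kappa_i(\CP)$. Apply Proposition~\ref{P:converse} with $\phi_0=x+p_i(\bn)$. By \eqref{E:joint}, we obtain a totally ergodic nilsystem and continuous functions $f_0,\dots,f_s$ with $\limav a\neq0$. Moreover, the sequence $f_i(T^xx_0)$ is orthogonal to all $k$-step nilsequences. The factor $\CZ_k$ of an ergodic nilsystem is a $k$-step nilsystem, with a continuous factor map \cite{HK18}. It follows that $\E(f_i|\CZ_k)=0$, and so $\CZ_k$ is not characteristic at $i$. \qed

\subsection{Proof of Theorem~\ref{T:Weyl}}
Put $q_1=n^3$, $q_2=n^3-n^2+n$, and $q_3=n^3-2n^2+n$.

We first give an identity of rank two. Let $P(y_1,y_2):=y_1y_2(y_1-y_2)^2$. For a polynomial $p$, write $M(p):=(x_1+p(n_1))(x_2+p(n_2))$. Then
\begin{align*}
M(0)-M(n)-M(q_1)+M(n+n^3)&=n_1^3n_2+n_1n_2^3,\\
M(n+n^3)-2M(q_2)+M(q_3)&=2n_1^2n_2^2 .
\end{align*}
The difference of the right sides is $P(n_1,n_2)$. Since $P$ is homogeneous of degree $4$, we obtain
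$$
\frac1{24}\sum_{j=0}^4(-1)^j\binom4jP(x_1+jn_1,x_2+jn_2)=M(0)-M(n)-M(q_1)+2M(q_2)-M(q_3).
$$
Thus $\kappa_1(\CP)\geq4$. By Theorem~\ref{T:HK}, the factor $\CZ_3$ is not characteristic, even for totally ergodic systems.

Now consider an identity of rank one,
$$
\sum_{j=0}^4A_j(x+jn)=\sum_{i=1}^3P_i(x+q_i(n))=:R(x,n).
$$
Suppose that $D:=\max_i\deg P_i\geq2$, and let $c_i$ be the coefficient of $y^D$ in $P_i$. There are three cases.
\begin{itemize}
\item If $c_1+c_2+c_3\neq0$, the top homogeneous part of $R$ is a nonzero multiple of $n^{3D}$.
\item If $c_1+c_2+c_3=0$ and $c_2+2c_3\neq0$, it is a nonzero multiple of $n^{3D-1}$.
\item Otherwise $(c_1,c_2,c_3)=c\,(1,-2,1)$ with $c\neq0$. Expanding the powers, we find that $R$ equals $cD(D-2)n^{3D-2}$ plus terms of degree at most $3D-3$.
\end{itemize}
So either the top part of $R$ is a nonzero multiple of $n^m$ with $m\geq5$, or else $D\leq2$ and $\deg R\leq3$. The second alternative also holds when $D\leq1$.

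The homogeneous part of degree $m$ of the left side has the form $\sum_{j=0}^4a_j(x+jn)^m$. Suppose that it is a multiple of $n^m$ with $m\geq5$, or that it is zero with $m\geq4$. Then $\sum_ja_jj^b=0$ for $b=0,\dots,4$, so all $a_j$ vanish. This excludes the first alternative, and it shows that $\deg A_j\leq3$ for every $j$.

Hence all identities of rank one have degree at most $3$. This degree is attained, since $\sum_j(-1)^j\binom4j(x+jn)^3=0$. By \cite{K23}, the Weyl complexity is $3$. \qed

\end{document}
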